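\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\E{\mathbb E}
\renewcommand\Pr{\mathbb P}
\newcommand\Fp{\mathbb F_p}
\newcommand\cH{\mathcal H}
\newcommand\cW{\mathcal W}
\newcommand\cA{\mathcal A}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Regular graphs with smaller diameter than random ones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph of maximum degree $d$ and diameter $k$ has at most $M=M(d,k)$ vertices, where $M$ is the Moore bound. For $d$ fixed and $k$ large, the best known examples since 1982 have been random regular graphs, which cannot have more than $(1/2+o(1))M/\log M$ vertices. For every $d\ge3$ we obtain $d$-regular graphs of diameter at most $k$ with $(1-o(1))M/\log M$ vertices. We also show that such graphs can be found deterministically in time polynomial in their order. This solves the problem of matching the diameter of random regular graphs by a polynomial-time construction. The graphs are cyclic lifts of a small expander of large girth, and we determine the asymptotic distribution of the diameter of a random lift of this kind.
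\end{abstract}

\section{Introduction and main results}

For $d\ge 3$ and $k\ge 1$, let $n(d,k)$ be the largest order of a graph with maximum degree at most $d$ in which any two vertices are at distance at most $k$. Counting outwards from one vertex gives the \emph{Moore bound}
\[
 n(d,k)\le M=M(d,k)=1+d\sum_{i=0}^{k-1}(d-1)^i=\frac{d(d-1)^k-2}{d-2}.
\]
The \emph{degree--diameter problem} asks how close to this bound one can come. Here we consider the sparse case, in which $d$ is fixed and $k\to\infty$. The best lower bound in this case has been that given by random $d$-regular graphs. We have two aims: to do better than random graphs, and to do so deterministically.

Logarithms are natural unless a base is shown, and all implicit constants may depend on $d$. We write \emph{whp} for `with probability tending to $1$'.

\begin{theorem}\label{th:main}
Let $d\ge 3$ be fixed. As $k\to\infty$,
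\[
 n(d,k)\ge \frac{M}{\log M+O(\log\log M)},
\]
and this bound is attained by $d$-regular graphs.
\end{theorem}

\begin{theorem}\label{th:det}
Let $d\ge 3$ be fixed. There is a deterministic algorithm which, given $k$, outputs a $d$-regular graph of diameter at most $k$ with $(1-o(1))M/\log M$ vertices, in time polynomial in the number of vertices.
\end{theorem}

Both results use the following construction. Let $H$ be a $d$-regular graph on $N$ vertices, and let $p$ be a prime. Give each directed edge $uv$ of $H$ a \emph{voltage} $\xi(uv)\in\Fp$, with $\xi(vu)=-\xi(uv)$. The \emph{lift} $H^\xi$ has vertex set $V(H)\times\Fp$, with $(u,a)$ adjacent to $(v,a+\xi(uv))$ for every edge $uv$ and every $a$. It is $d$-regular and has $n=Np$ vertices. In a \emph{random lift}, the voltages of different edges are independent and uniform.

We call $H$ a \emph{$\rho$-expander} if, apart from one copy of $d$, all its adjacency eigenvalues have absolute value at most $\rho$.

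\begin{theorem}\label{th:dist}
Fix $d\ge3$ and $\rho<d$. Let $H$ be a $d$-regular $\rho$-expander with $N$ vertices and girth $g$, and let $p$ be prime. Suppose that $n=Np\to\infty$, that $\log N=o(\log n)$, and that $g/\log\log n\to\infty$. Then the random lift satisfies
\[
 \Pr\bigl(\diam(H^\xi)\le k\bigr)=\exp\Bigl(-\frac{Nn}{2}\,e^{-M(d,k)/n}\Bigr)+o(1),
\]
uniformly in $k$. In particular, its diameter is concentrated on two consecutive values.
\end{theorem}

Thus a random lift has diameter at most $k$ whp once $M\ge(1+\eps)n\log n$. A random regular graph needs $M$ to be twice as large.

\begin{proposition}\label{pr:rrg}
Fix $d\ge 3$ and $\eps>0$. If $M(d,k)\le(2-\eps)n\log n$, then whp a uniformly random $d$-regular graph on $n$ vertices has diameter greater than $k$.
\end{proposition}

The comparison is simplest when $d=3$, as $M$ then roughly doubles with each increase in $k$. Whenever $M(3,k)/(n\log n)$ lies in $[1+\eps,2-\eps]$, the lifts in Theorem~\ref{th:dist} whp have diameter $k$, while random cubic graphs of the same order whp have diameter at least $k+1$. Our results fall short of determining the order of magnitude of $n(d,k)$: a factor of $\log M$ still separates Theorem~\ref{th:main} from the Moore bound.

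We turn to earlier work, referring to Miller and \v Sir\'a\v n~\cite{MS} for a survey. Bollob\'as and Fernandez de la Vega~\cite{BF} showed that a random $d$-regular graph whp has diameter at most $k$ if $(d-1)^{k-1}\ge(2+\eps)dn\log n$. This gives
\[
 n(d,k)\ge\Bigl(\frac{d-2}{2d^2(d-1)}-o(1)\Bigr)\frac{M}{\log M},
\]
where the constant is $1/36$ for cubic graphs. Bollob\'as and Chung~\cite{BC} obtained a bound of the same order from a cycle with a random matching added. Much of the gap between these constants and $1$ is slack in the analysis. Proposition~\ref{pr:rrg} shows that the last factor of $2$ is not. We claim no novelty for the proposition itself: it is a sharp form of the lower bound in~\cite{BF}, and the distribution of the diameter of a random regular graph has been announced by Sanwalani and Wormald~\cite{SW}.

In the opposite regime, with $k$ fixed and $d\to\infty$, Cames van Batenburg and Korsky~\cite{CK} recently proved that $n(d,k)\sim M$. Their result does not apply to fixed $d$.

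The problem of constructing bounded-degree graphs with diameter as small as that of random graphs goes back to the 1980s; see Chung~\cite{Ch}. Jerrum and Skyum~\cite{JS} found cubic graphs of diameter about $1.47\log_2n$. Capalbo~\cite{Cap} reached $(1+o(1))\log_{d-1}n$ when $d-1$ is a prime power. Theorem~\ref{th:det} gives diameter $\log_{d-1}n+\log_{d-1}\log n+O(1)$ for every $d$, with a better additive constant than random regular graphs achieve. Our graphs are explicit only in the algorithmic sense, as we have no formula for the voltages.

Voltage graphs were introduced by Gross~\cite{G}. Computer searches among them have produced many of the record graphs for small $d$ and $k$; see Loz and \v Sir\'a\v n~\cite{LS}. The eigenvalues of random cyclic lifts were studied by Agarwal, Chandrasekaran, Kolla and Madan~\cite{ACKM}.

The reason that lifts help is easy to state. In a lift, as in a random regular graph, two given vertices are at distance greater than $k$ with probability about $e^{-M/n}$. But $\Fp$ acts on the lift by automorphisms, so there are only about $Nn/2$ essentially different pairs, in place of $n^2/2$. Christofides and Markstr\"om~\cite{CM} observed the same saving for random Cayley graphs of diameter two. The difficulty is to justify the estimate $e^{-M/n}$, which is polynomially small in $n$, when there is very little randomness available. The graphs in Theorem~\ref{th:main} are specified by only $(\log n)^{O(1)}$ bits.

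Two vertices of the lift are far apart exactly when the vector of voltages avoids a certain family of hyperplanes. Section~\ref{sec:hyp} gives a general estimate for such events, and Section~\ref{sec:walks} gives the walk counts needed to apply it. Theorems~\ref{th:main} and~\ref{th:dist} are proved in Section~\ref{sec:random}, Theorem~\ref{th:det} in Section~\ref{sec:det}, and Proposition~\ref{pr:rrg} in Section~\ref{sec:rrg}.

\section{Avoiding hyperplanes}\label{sec:hyp}

A \emph{hyperplane} in $\Fp^m$ is the solution set of an equation $\sum_i a_i\xi_i=c$ with some $a_i\ne0$. It \emph{involves} the coordinates $\xi_i$ with $a_i\ne0$.

The next lemma plays the role of Janson's inequality, which is not available because our events are not monotone. The proof conditions successively on having avoided the hyperplanes so far. This is in the spirit of Boppana and Spencer~\cite{BS}, and of the method of Balister, Bollob\'as, Morris, Sahasrabudhe and Tiba~\cite{BBMST} for covering systems.

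\begin{lemma}\label{l:hyp}
Let $\cH$ be a set of $\La p$ distinct hyperplanes in $\Fp^m$ such that each coordinate is involved in at most $\theta p$ of them, where $\theta\le1/2$. Let $\xi$ be uniform on $\Fp^m$, and let $\cA$ be the event that $\xi$ lies on no member of $\cH$. Then
\begin{equation}\label{e:hyp}
 e^{-(1+\theta)\La}\le\Pr(\cA)\le e^{-(1-2\theta)\La}.
\end{equation}
Moreover, there is a non-negative supermartingale $\Phi_j=\Phi_j(\xi_1,\dots,\xi_j)$, $0\le j\le m$, with $\Phi_0=1$, such that $\Phi_m\ge e^{(1-2\theta)\La}$ on $\cA$, and $\Phi_j=\Phi_{j-1}$ whenever no member of $\cH$ involves $\xi_j$. Its values are rational, and can be computed in time polynomial in $m$, $p$ and $|\cH|$.
\end{lemma}

\begin{proof}
Let $\cH_i$ consist of the hyperplanes whose last involved coordinate is $\xi_i$, and set $\alpha_i=|\cH_i|/p$. Then $\alpha_i\le\theta$ and $\sum_i\alpha_i=\La$. Write each member of $\cH_i$ as $\xi_i=f(\xi_1,\dots,\xi_{i-1})$ with $f$ affine, and identify it with $f$. Let $\beta_ip$ be the number of distinct values taken at $\xi$ by the functions $f\in\cH_i$, so $\beta_i\le\alpha_i$.

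Let $\cA_j$ be the event that $\xi$ avoids $\cH_1\cup\dots\cup\cH_j$. Given values $\xi_1,\dots,\xi_{j-1}$ for which $\cA_{j-1}$ holds, the probability of $\cA_j$ is $1-\beta_j$. Hence $\Pr(\cA)\ge\prod_j(1-\alpha_j)$. Since $1-x\ge e^{-x-x^2}$ on $[0,1/2]$, the lower bound follows.

For the upper bound we must control the differences $\alpha_i-\beta_i$. Consider a pair of distinct members $f,f'$ of the same $\cH_i$. If $f-f'$ is constant, then $f$ and $f'$ never agree. Otherwise, let $\xi_j$ be the last coordinate on which $f-f'$ depends, and say that the pair is \emph{decided at $j$}. At least one of $f$ and $f'$ involves $\xi_j$; choose one that does, and call it the \emph{marked} member of the pair. If $c_j$ pairs are decided at $j$, then
\begin{equation}\label{e:cj}
 \sum_j c_j\le\sum_i(\alpha_ip)^2/2\le\theta\La p^2/2.
\end{equation}

Let $D_jp$ be the number of hyperplanes that are marked in at least one pair which is decided at $j$ and agrees at $\xi$. Then $D_j$ is a function of $\xi_1,\dots,\xi_j$. Also $D_j\le\theta$, because all these hyperplanes involve $\xi_j$. If we delete the hyperplanes counted by $D_1,\dots,D_m$, then no two remaining members of any $\cH_i$ agree at $\xi$. Therefore
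\begin{equation}\label{e:def}
 \sum_i\beta_i+\sum_jD_j\ge\La.
\end{equation}

Condition on $\xi_1,\dots,\xi_{j-1}$ and on $\cA_j$. Then $\xi_j$ is uniform on a set of at least $p/2$ values, and each pair decided at $j$ agrees for only one value of $\xi_j$. So the conditional expectation of $D_j$ is at most $2c_j/p^2$. It follows that
\[
 \Phi_j=\mathbf 1_{\cA_j}\prod_{i\le j}\frac{1+2D_i}{(1-\beta_i)(1+4c_i/p^2)}
\]
is a supermartingale. As $1+2x\ge e^x$ on $[0,1]$, the bounds \eqref{e:cj} and \eqref{e:def} show that $\Phi_m\ge e^{\La-2\theta\La}$ on $\cA$. Markov's inequality now gives the upper bound in \eqref{e:hyp}. The remaining assertions are clear from the formula for $\Phi_j$.
\end{proof}

\section{Walks in the base graph}\label{sec:walks}

Set $b=d-1$. In this section $H$ is a $d$-regular $\rho$-expander with $N$ vertices and girth $g$, where $\rho<d$ is fixed, and $n=Np\to\infty$. We write $\la=M/n$, and assume that
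\begin{equation}\label{e:stand}
 \log N=o(\log n)\qquad\text{and}\qquad \frac{\log n}{2d}\le\la\le2d\log n.
\end{equation}
Then $k\sim\log_bn$, $\la=\Theta(k)$ and $p=n^{1-o(1)}$. Note also that $\la p=M/N=\Theta(b^k/N)$.

\subsection{Counting non-backtracking walks}

A walk is \emph{non-backtracking} if it never uses an edge twice in succession. In a forest such a walk is a path, and is determined by its ends. Hence two distinct non-backtracking walks in $H$ with the same ends have total length at least $g$. We use this fact repeatedly.

Let $W_t(u,v)$ be the number of non-backtracking walks of length $t$ from $u$ to $v$.

\begin{lemma}\label{l:mix}
There is a constant $\gamma=\gamma(d,\rho)<1$ such that, for $t\ge1$,
\[
 W_t(u,v)=db^{t-1}/N+O\bigl((\gamma b)^t\bigr).
\]
The number of these walks that start with a given edge at $u$ is $b^{t-1}/N+O((\gamma b)^t)$.
\end{lemma}

\begin{proof}
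If $A$ is the adjacency matrix, then $W_1=A$, $W_2=A^2-dI$, and $W_{t+1}=AW_t-bW_{t-1}$ for $t\ge2$. The matrix $W_t$ multiplies constant vectors by $db^{t-1}$. For $|\nu|\le\rho$, the roots of $z^2-\nu z+b$ have modulus at most some $z_0=z_0(d,\rho)$ with $\sqrt b\le z_0<b$. So all other eigenvalues of $W_t$ are $O(tz_0^t)$. This proves the first statement, for any $\gamma\in(z_0/b,1)$.

Let $W_t(uu',v)$ count the walks that start with the edge $uu'$. For $t\ge2$,
\[
 W_t(uu',v)+W_{t-1}(u'u,v)=W_{t-1}(u',v).
\]
Since $b^{t-1}+b^{t-2}=db^{t-2}$, the error in the second statement grows by $O((\gamma b)^t)$ in passing from $t-1$ to $t$. As $\gamma b>1$, the result follows.
\end{proof}

We shall need two upper bounds. Since $N\gamma^{k/6}\to0$, we have
\begin{equation}\label{e:long}
 W_t(u,v)=O(b^t/N)\qquad\text{for }t\ge k/6.
\end{equation}
Also, if $2a<g$, then the last $a$ steps of a non-backtracking walk to $v$ are determined by the earlier ones. Thus
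\begin{equation}\label{e:short}
 W_t(u,v)=O(b^{t-a})\qquad\text{for }t\ge a,\ 2a<g.
\end{equation}

\subsection{The neighbourhoods of the ends}\label{ss:ends}

Let $\cW(u,v)$ be the set of non-backtracking walks from $u$ to $v$ of length at most $k$. An edge close to $u$ or $v$ lies on a large proportion of these walks, so such edges need separate treatment.

Fix an integer $r\ge1$, on which implicit constants may now depend. Let $\ell=\lceil5\log_bk\rceil$, let $L$ be an integer with $0\le L\le\sqrt k$, and assume that
\begin{equation}\label{e:girth}
 g>4^{2r^2+2}(L+\ell).
\end{equation}
We shall take $L=0$ in Section~\ref{sec:random}; larger $L$ is needed only in Section~\ref{sec:det}.

Let $S$ be a set of at most $2r$ vertices. There are fewer than $2r^2$ pairs of vertices in $S$. So we may choose $h=4^j(L+\ell)$, with $0\le j<2r^2$, such that no two vertices of $S$ are at a distance in $(h,4h]$. Note that $g>16h$ and $h=o(k)$.

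Let $R$ be the subgraph formed by the edges with an end at distance less than $h$ from $S$. It has $O(b^h)$ vertices, and it contains the first $h$ and last $h$ edges of any walk between vertices of $S$.

By the choice of $h$, being at distance at most $h$ is an equivalence relation on $S$, and its classes correspond to the components of $R$. Each component has diameter at most $3h$, and distinct components are at distance greater than $2h$ in $H$. Since $g>6h+1$, it follows that $R$ is a forest. We also have the following property:
\begin{equation}\label{e:return}
 \parbox{0.8\textwidth}{a non-backtracking walk that has both ends in $V(R)$, and uses an edge outside $R$, has length greater than $2h$.}
\end{equation}
This is clear if the ends lie in different components. If they lie in the same component, then the length is at least $g-3h$.

For $u,v\in S$, call a non-backtracking walk $x_0x_1\cdots x_t$ from $u$ to $v$ \emph{plain} if
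\begin{itemize}
\item $t\ge k/2$, and the edges of the walk outside $R$ are consecutive, forming a subwalk that we call its \emph{middle};
\item whenever $x_i$ and $x_j$ belong to the middle and are at distance at most $L$ in $H$, we have $|i-j|\le L$.
\end{itemize}
The middle of a plain walk has length at least $k/2-6h$. As $L<g$, it is a path.

\begin{lemma}\label{l:plain}
For $u,v\in S$ the following hold.
\begin{enumerate}
\item[(i)] $|\cW(u,v)|=(1+O(k^{-3}))\la p$.
\item[(ii)] For any edge $e$, only $O(k^{-3}p)$ walks in $\cW(u,v)$ use $e$ at a step other than their first $\ell$ and last $\ell$ steps.
\item[(iii)] All but $O(k^{-3}\la p)$ walks in $\cW(u,v)$ are plain.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by summing Lemma~\ref{l:mix} over $t$. There are $O(b^{k/2})=o(k^{-3}p)$ walks of length less than $k/2$. So for (ii) and (iii) we fix $t\in[k/2,k]$, and sum over $t$ at the end, using $\sum_{t\le k}b^t/N=O(\la p)$.

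Suppose that $a\le2h$ and $a\le i\le t-a$. One of $i$ and $t-i$ is at least $k/4$. So, by \eqref{e:long} and \eqref{e:short}, the number of walks with $x_i$ equal to a given vertex $z$ is at most
\begin{equation}\label{e:via}
 W_i(u,z)W_{t-i}(z,v)=O(b^{t-a}/N).
\end{equation}
Take $a=\ell$, and sum over $i$ and over the two ends $z$ of $e$. This gives $O(k^{-4}b^t/N)$, and (ii) follows since $\la=O(k)$.

For (iii), note that every walk of length $t>3h$ uses an edge outside $R$. If such edges are not consecutive, then some $x_i\in V(R)$ has one before it and one after it. By \eqref{e:return} we then have $2h<i<t-2h$. Applying \eqref{e:via} with $a=2h$, the number of such walks is $O(kb^h\cdot b^{t-2h}/N)=O(k^{-4}b^t/N)$.

If the second condition fails, then there are $h\le i<j\le t-h$ with $j-i>L$ such that $x_i$ and $x_j$ are at distance at most $L$. This forces $j-i\ge g-L\ge h$. For given $i$ and $j$, the number of such walks is at most
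\[
 \sum_{z,z'}W_i(u,z)\,W_{j-i}(z,z')\,W_{t-j}(z',v),
\]
where the sum is over pairs at distance at most $L$. All three lengths are at least $h$, and one of them is at least $k/6$. Bound the corresponding factor by \eqref{e:long}. At least one of the other two factors is the first or the last; keep such a factor, and bound the remaining one by \eqref{e:short}. If the factor kept has length $t'$, then its sum over $z$ and $z'$ is $O(b^{t'+L})$. The total is therefore $O(b^{t+L-h}/N)=O(k^{-5}b^t/N)$. Summing over $i$ and $j$ completes the proof.
\end{proof}

\section{Random voltages}\label{sec:random}

The voltage $\xi(w)$ of a walk $w$ is the sum of the voltages of its directed edges. After fixing an orientation of each edge, $\xi(w)$ is a linear form in the edge voltages.

Call a triple $(u,v,y)\in V(H)^2\times\Fp$ \emph{far} if $(u,0)$ and $(v,y)$ are at distance greater than $k$ in $H^\xi$. Walks in $H$ lift to $H^\xi$, and shortest paths in $H^\xi$ project to non-backtracking walks. Hence
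\begin{equation}\label{e:far}
 (u,v,y)\text{ is far}\iff \xi(w)\ne y\text{ for all }w\in\cW(u,v).
\end{equation}
Translation in the second coordinate is an automorphism of $H^\xi$, so $\diam(H^\xi)\le k$ if and only if no triple is far.

The \emph{reverse} of $(u,v,y)$ is $(v,u,-y)$, and one is far if and only if the other is. We may assume that $p$ is odd, so no far triple is its own reverse. Let $2X$ be the number of far triples, and set
\[
 \mu=Nne^{-\la}/2=N^2pe^{-\la}/2.
\]

\begin{lemma}\label{l:mom}
Fix $r\ge1$. Assume \eqref{e:stand}, and \eqref{e:girth} with $L=0$. Then for a random lift,
\[
 \E\bigl(X(X-1)\cdots(X-r+1)\bigr)=(1+o(1))\mu^r+o\bigl((1+\mu)^{r-1}\bigr).
\]
\end{lemma}

\begin{proof}
The left-hand side, multiplied by $2^r$, is the expected number of sequences $(u_i,v_i,y_i)_{i\le r}$ of far triples in which no two triples are equal or reverse to each other. Fix the vertices $u_i$ and $v_i$. Let $S$ be the set they form, and define $R$ as in Subsection~\ref{ss:ends}.

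We may assume that the voltages on $R$ are zero. Indeed, as $R$ is a forest, there is a function $\phi:V(H)\to\Fp$, depending only on the voltages on $R$, such that $\xi'(zz')=\xi(zz')+\phi(z)-\phi(z')$ vanishes on $R$. The values of $\xi'$ outside $R$ are independent and uniform. Replacing $\xi$ by $\xi'$ replaces each $y_i$ by $y_i+\phi(u_i)-\phi(v_i)$, which does not change the number of sequences being counted.

We now regard the voltages outside $R$ as the coordinates. Each $w\in\cW(u_i,v_i)$ for which the form $\xi(w)$ is non-zero gives a hyperplane $\xi(w)=y_i$. By Lemma~\ref{l:plain}(ii), Lemma~\ref{l:hyp} applies to these hyperplanes with $\theta=O(k^{-3})$. It remains to count how many of them are distinct.

If $w$ is plain, then $\xi(w)$ has coefficient $\pm1$ on the edges of the middle of $w$, and $0$ elsewhere. So plain walks for the $i$th and $j$th triples can give the same hyperplane in only two ways:
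\begin{equation}\label{e:same}
 \parbox{0.8\textwidth}{their middles are equal and $y_i=y_j$, or their middles are reverses of each other and $y_i=-y_j$.}
\end{equation}
Also, as $R$ is a forest, a plain walk is determined by its ends and its middle.

Let $q$ be the number of distinct non-zero values among $y_1,\dots,y_r$, counted up to sign.

\medskip\noindent\emph{Case 1: $q=r$.} There are $(1+o(1))p^r$ such choices of the $y_i$. As no $y_i$ is zero, walks whose form is zero impose no condition in \eqref{e:far}. By \eqref{e:same}, the plain walks give distinct hyperplanes. So by Lemma~\ref{l:plain} there are $(1+O(k^{-3}))r\la p$ distinct hyperplanes in all. By Lemma~\ref{l:hyp}, all $r$ triples are far with probability
\[
 \exp\bigl(-r\la+O(k^{-3}\la)\bigr)=(1+o(1))e^{-r\la}.
\]

\noindent\emph{Case 2: $q<r$.} There are $O(p^q)$ such choices. We claim that the plain walks give at least $(q+1/7)\la p$ distinct hyperplanes.

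Choose one representative triple for each of the $q$ values. These give $(q-o(1))\la p$ distinct hyperplanes, as before. Let $(u,v,y)$ be one of the other triples. If $y=0$, then by \eqref{e:same} its plain walks give new hyperplanes, each at most twice, and the claim holds.

Otherwise, reversing this triple if necessary, we may assume that some representative has the form $(u',v',y)$. Then $(u',v')\ne(u,v)$. Call a walk in $\cW(u,v)$ \emph{outward} if it has length exactly $k$, does not start with the first edge of a path in $R$ from $u$ to $u'$, and does not end with the last edge of a path in $R$ from $v'$ to $v$. This excludes at most one first edge and at most one last edge. By Lemmas~\ref{l:mix} and~\ref{l:plain}(iii), the number of plain outward walks is at least
\[
 (d-2-o(1))\frac{b^{k-1}}{N}=\Bigl(\frac{(d-2)^2}{d(d-1)}-o(1)\Bigr)\la p\ge\Bigl(\frac16-o(1)\Bigr)\la p.
\]

Suppose that such a walk $w$ gave the same hyperplane as a plain walk $w'\in\cW(u',v')$. As $y\ne0$, the two would have the same middle. So $R$ would contain a path from $u'$ to $u$, and a path from $v$ to $v'$. Attach these paths to the ends of $w$. Since $w$ is outward, the result is non-backtracking. It has the same ends and middle as $w'$, so it equals $w'$. But its length exceeds $k$, a contradiction. Thus the plain outward walks give distinct new hyperplanes, proving the claim.

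By Lemma~\ref{l:hyp}, in Case 2 all $r$ triples are far with probability $O(e^{-(q+1/7)\la})$.

\medskip
Summing over the $N^{2r}$ choices of the vertices, the expected number of sequences is
\[
 (1+o(1))(2\mu)^r+O\Bigl(N^{2r}e^{-\la/7}\sum_{q<r}(pe^{-\la})^q\Bigr).
\]
Since $pe^{-\la}\le2\mu$, and $N^{2r}e^{-\la/7}\to0$ by \eqref{e:stand}, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dist}]
Let $k=k(n)$ be arbitrary, and suppose first that $\la$ lies in the range in \eqref{e:stand}. Then \eqref{e:girth} holds with $L=0$ for each fixed $r$ and all large $n$. Passing to a subsequence, we may assume that $\mu\to\mu_0\in[0,\infty]$. If $\mu_0<\infty$, then Lemma~\ref{l:mom} and the method of moments show that $X$ converges in distribution to a Poisson variable with mean $\mu_0$. If $\mu_0=\infty$, then the cases $r=1,2$ and Chebyshev's inequality give $X>0$ whp. Either way, $\Pr(X=0)=e^{-\mu}+o(1)$.

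Since $M(d,k+1)=bM(d,k)+2$, successive values of $\la$ differ by a factor between $2$ and $d$. So some $k$ gives $\la\in[(\log n)/(2d),(\log n)/2]$, where both sides of the claimed formula tend to $0$. Another gives $\la\in[2\log n,2d\log n]$, where both sides tend to $1$. Monotonicity in $k$ deals with all $\la$ outside the range in \eqref{e:stand}. Finally, at most one $k$ has $\la/\log n\in[3/4,5/4]$, which gives the concentration.
\end{proof}

To deduce Theorem~\ref{th:main} we need suitable base graphs. These are provided by the following result of Paredes~\cite{P}.

\begin{theorem}\label{th:paredes}
Fix $d\ge3$ and $\rho>2\sqrt{d-1}$. For all large $N_0$ there is a $d$-regular $\rho$-expander with $\Theta(N_0)$ vertices and girth $\Omega(\log N_0)$. Moreover, one with $\Theta(N_0)$ vertices and girth $\Omega(\sqrt{\log N_0})$ can be constructed deterministically in time polynomial in $N_0$.\hfill$\Box$
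\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix $\rho\in(2\sqrt{d-1},d)$. By Theorem~\ref{th:paredes} there is a $d$-regular $\rho$-expander $H$ with $N=k^{O(1)}$ vertices that satisfies \eqref{e:girth} with $r=1$ and $L=0$.

Let $p$ be the largest prime not exceeding $x=M/(N\log(MN))$. The prime number theorem with its classical error term gives $p=(1-O(1/\log x))x$. Hence
\[
 n=Np=\frac{M}{\log M+O(\log\log M)},
\]
and \eqref{e:stand} holds. As $\la\ge\log(MN)$, we have $\mu\le n/(2M)\to0$. By Lemma~\ref{l:mom} with $r=1$, whp the random lift has diameter at most $k$.
\end{proof}

\section{A deterministic construction}\label{sec:det}

We prove Theorem~\ref{th:det} by choosing the voltages one at a time, using the supermartingales of Lemma~\ref{l:hyp} as pessimistic estimators in the sense of Raghavan~\cite{R}.

There is one obstacle. In Section~\ref{sec:random} we first disposed of the voltages near $u$ and $v$, but the algorithm must use a single order for all pairs $(u,v)$. We therefore allow non-zero voltages only on a sparse set of edges. At most two of these are very close to $u$ or $v$, and we can afford to sum over all their possible values.

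\subsection{A sparse set of voltages}

We may assume that $k$ is large. Set
\[
 s=\lceil4\log_b\log k\rceil\qquad\text{and}\qquad L=\lceil(\log k)^{10}\rceil.
\]
Fix $\rho\in(2\sqrt{d-1},d)$, and construct $H$ by the second part of Theorem~\ref{th:paredes}, with $N_0=\lceil\exp((\log k)^{21})\rceil$. Then \eqref{e:girth} holds with $r=1$. Let $p$ be the largest prime for which
\begin{equation}\label{e:ladet}
 \la=\frac{M}{Np}\ge\bigl(1+(\log k)^{-1/2}\bigr)\log M.
\end{equation}
Then $n=Np=(1-o(1))M/\log M$, and \eqref{e:stand} holds.

Choose greedily a maximal set $F$ of edges of $H$ such that ends of distinct edges of $F$ are at distance at least $s$. By maximality, every vertex is within distance $s$ of an end of an edge of $F$. Edges outside $F$ receive voltage zero.

For vertices $u$ and $v$, define $h$, $R$ and plain walks using $S=\{u,v\}$. Let $F_{uv}$ be the set of edges of $F$ with an end at distance less than $s/2$ from $u$ or $v$. Then $|F_{uv}|\le2$, and these edges lie in $R$. Call a plain walk in $\cW(u,v)$ \emph{useful} if
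\begin{enumerate}
\item[(a)] none of its first $\ell$ or last $\ell$ edges lies in $F\setminus F_{uv}$, and
\item[(b)] any $L$ consecutive edges of the walk include an edge of $F$.
\end{enumerate}

\begin{lemma}\label{l:useful}
There are $(1-O(1/\log k))\la p$ useful walks in $\cW(u,v)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:plain}, it suffices to show that for each $t\in[k/2,k]$, only $O(b^t/(N\log k))$ walks of length $t$ violate (a) or (b).

Consider the non-backtracking walks from $u$ of length $i+1\le\ell$ whose last edge is in $F\setminus F_{uv}$. Necessarily $i\ge s/2$. If two such walks share their first $i+1-\lfloor s/2\rfloor$ edges, then their last edges are at distance less than $s$. These edges are then equal, and by the girth condition so are the walks. Hence there are $O(b^{i-s/2})$ such walks. By \eqref{e:long}, each extends to $O(b^{t-i}/N)$ walks of length $t$ ending at $v$. The same argument applies at $v$. So the number of walks violating (a) is $O(\ell b^{t-s/2}/N)=O(b^t/(N\log k))$.

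Next, any non-backtracking walk has a non-backtracking continuation of length at most $2s+2$ that uses an edge of $F$. To find one, take any $s+1$ further steps, then a shortest path to an end of an edge $e\in F$, and cancel any backtracking. The first new step survives the cancellation. Finally, traverse $e$, unless it was the last edge used.

It follows that, among the non-backtracking walks of length $L$ from any vertex, the proportion avoiding $F$ is
\[
 O\Bigl((1-b^{-2s-2})^{L/(2s+2)}\Bigr)=O(k^{-2}),
\]
as $b^{2s+2}=O((\log k)^8)$. Now fix the position of $L$ consecutive edges in a walk of length $t$. One of the two remaining parts of the walk has length at least $k/6$. Count the rest of the walk starting from the other end, and apply \eqref{e:long} to this part. We find that $O(k^{-2}b^t/N)$ walks avoid $F$ at the given position. So $O(k^{-1}b^t/N)$ walks violate (b).
\end{proof}

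A \emph{case} is a tuple $\kappa=(u,v,y,\eta)$, where $y\in\Fp$ and $\eta$ is an assignment of voltages to $F_{uv}$. After substituting $\eta$, each $\xi(w)$ is an affine function of the voltages on $F\setminus F_{uv}$. Call $\kappa$ \emph{trivial} if this function is identically equal to $y$ for some $w\in\cW(u,v)$.

\begin{lemma}\label{l:distinct}
In a non-trivial case, the equations $\xi(w)=y$, for useful $w\in\cW(u,v)$, define distinct hyperplanes in $\Fp^F$. Each coordinate is involved in $O(k^{-3}p)$ of them, and those in $F_{uv}$ are involved in none.
\end{lemma}

\begin{proof}
The second statement follows from (a) and Lemma~\ref{l:plain}(ii).

Let $w$ be useful. By (b), its middle contains edges of $F$. Each of these has coefficient $\pm1$ in $\xi(w)$, and no other edge outside $R$ appears. In particular, the equation defines a hyperplane. Let $\sigma(w)$ be the part of the middle that begins with the first of these edges and ends with the last. The parts of $w$ before and after $\sigma(w)$ each have length at most $3h+L\le4h$.

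Suppose that useful walks $w$ and $w'$ give the same hyperplane. Then $\sigma(w)$ and $\sigma(w')$ contain the same edges of $F$. Between consecutive edges of $F$, the walk $\sigma(w')$ takes fewer than $L$ steps, joining two vertices of the middle of $w$. As $w$ is plain, these vertices are at most $L$ apart along its middle. Since $g>2L$, the two routes between them coincide. So $\sigma(w')$ runs along the middle of $w$, and is therefore either $\sigma(w)$ or its reverse.

If $\sigma(w')=\sigma(w)$, then $g>8h$ gives $w'=w$.

Otherwise, the two equations are proportional with factor $-1$, so $\xi(w)+\xi(w')$ is identically $2y$. Let $P$ be the part of $w$ before $\sigma(w)$, followed by the part of $w'$ after $\sigma(w')$. Define $P'$ in the same way with $w$ and $w'$ exchanged. Both are walks from $u$ to $v$ of length at most $8h$, and
\[
 \xi(w)+\xi(w')=\xi(P)+\xi(P').
\]
Cancelling backtracking does not alter voltages. Since $g>16h$, it turns $P$ and $P'$ into the same walk $w_0\in\cW(u,v)$. Thus $2\xi(w_0)$ is identically $2y$. As $p$ is odd, the case is trivial, a contradiction.
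\end{proof}

\subsection{Choosing the voltages}

\begin{proof}[Proof of Theorem~\ref{th:det}]
List the voltages on $F$ as $\xi_1,\dots,\xi_m$, and for the moment let them be independent and uniform. For each non-trivial case $\kappa=(u,v,y,\eta)$, let $\Phi^\kappa_j$ be the supermartingale that Lemma~\ref{l:hyp} associates with the hyperplanes of Lemma~\ref{l:distinct}. Let $\pi^\kappa_j$ be the conditional probability, given $\xi_1,\dots,\xi_j$, that $\xi$ agrees with $\eta$ on $F_{uv}$.

The martingale $\pi^\kappa_j$ changes only at the edges of $F_{uv}$, and $\Phi^\kappa_j$ changes only at the other edges. Hence
\[
 \Psi_j=\sum_{\kappa\text{ non-trivial}}\pi^\kappa_j\,\Phi^\kappa_j
\]
is a supermartingale, with $\Psi_0\le N^2p$.

The algorithm chooses $\xi_1,\dots,\xi_m$ in turn. At step $j$ it tries all $p$ values, and takes one that minimizes $\Psi_j$. This ensures that $\Psi_m\le N^2p\le NM$. There are at most $N^2p^3$ cases, each with at most $M$ walks, so the running time is $M^{O(1)}=n^{O(1)}$.

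Suppose that some triple $(u,v,y)$ is far for the chosen voltages, and let $\eta$ be their restriction to $F_{uv}$. By \eqref{e:far}, the case $\kappa=(u,v,y,\eta)$ is non-trivial, and $\xi$ avoids all its hyperplanes. Also $\pi^\kappa_m=1$. By Lemmas~\ref{l:hyp}, \ref{l:useful} and~\ref{l:distinct}, together with \eqref{e:ladet},
\[
 \log\Psi_m\ge\log\Phi^\kappa_m\ge\bigl(1-O(1/\log k)\bigr)\la\ge\log M+\frac{\log M}{2\sqrt{\log k}}.
\]
Since $\log N=O((\log k)^{21})$ and $\log M=\Theta(k)$, this contradicts $\Psi_m\le NM$. So no triple is far, and $\diam(H^\xi)\le k$.
\end{proof}

\section{Comparison with random regular graphs}\label{sec:rrg}

\begin{proof}[Proof of Proposition~\ref{pr:rrg}]
We may assume that $\eps<1$, and that $k$ is as large as the hypothesis allows, so that $\la=M/n=\Theta(\log n)$. It suffices to work in the configuration model~\cite{B}, revealing the uniform pairing of the $dn$ half-edges one pair at a time.

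Let $\delta=\eps/7$ and $h=\lfloor\delta\log_bn\rfloor$, and fix a set $S$ of $\lfloor n^{1-3\delta}\rfloor$ vertices. Reveal all edges with an end at distance less than $h$ from $S$. In doing so we see $O(n^{1-2\delta})$ vertices. Call $v\in S$ \emph{clean} if its component $T_v$ in the revealed graph is the $d$-regular tree of depth $h$ rooted at $v$. The leaves of $T_v$ then carry $f=db^h=\Theta(n^\delta)$ unpaired half-edges.

Exploring from $v$ last shows that $v$ is clean with probability $1-O(n^{-\delta})$. So whp there are disjoint sets $S_1$ and $S_2$, each consisting of at least $|S|/3$ clean vertices. We condition on such an outcome. Let $Z$ count the pairs $(x,y)\in S_1\times S_2$ at distance greater than $k$. Set $Q=\sum_{j=h}^{k-h-1}db^j$, so that
\[
 Q=O(n^{1-\delta}\log n)\qquad\text{and}\qquad \frac{fQ}{dn}=\la+o(1).
\]

Revealing all edges with an end within distance $k-h-1$ of $x$ takes at most $Q$ further pairings. The pair $(x,y)$ is counted by $Z$ if and only if none of these meets $T_y$. This has probability at least
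\[
 \Bigl(1-\frac{f}{dn-O(n^{1-\delta}\log n)}\Bigr)^Q=(1+o(1))e^{-\la}.
\]
Hence $\E Z\ge(1+o(1))|S_1||S_2|e^{-\la}=\Omega(n^{\eps-6\delta})\to\infty$. By Chebyshev's inequality, it remains to show that two distinct pairs $(x,y)$ and $(x',y')$ are both counted with probability at most $(1+o(1))e^{-2\la}$.

Explore from $T_x$ through levels $j=h,\dots,k-h-1$. At level $j$, pair the unpaired half-edges of the vertices at that level, and put each previously unseen vertex reached in level $j+1$. If $x'\ne x$, then explore from $T_{x'}$ in the same way.

Each pairing reaches a vertex already seen with conditional probability $O(n^{-\delta}\log n)$. Each meets $T_{x'}\cup T_{y'}$ with conditional probability $O(f/n)$. By Chernoff's bound and induction on the level, the following statements hold outside an event of probability $\exp(-\Omega(n^{\delta/2}))$.
\begin{itemize}
\item If $x'\ne x$, then the first exploration uses at most $n^{\delta/2}$ half-edges of $T_{x'}\cup T_{y'}$.
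\item Each level starts with at least $f/2$ unpaired half-edges, of which a proportion at most $n^{-\delta/2}$ lead to vertices already seen.
\end{itemize}
When they hold, each exploration makes at least $Q'=(1-O(kn^{-\delta/2}))Q$ pairings.

Suppose that both pairs are counted. If $x=x'$, then $y\ne y'$, and every pairing must avoid the $2f$ half-edges of $T_y$ and $T_{y'}$. If $x\ne x'$, then the first exploration must avoid the $f$ half-edges of $T_y$, and the second must avoid the at least $f-n^{\delta/2}$ that remain at $T_{y'}$. In either case the probability is at most
\[
 \Bigl(1-\frac{f-n^{\delta/2}}{dn}\Bigr)^{2Q'}+\exp\bigl(-\Omega(n^{\delta/2})\bigr)=(1+o(1))e^{-2\la},
\]
as required.
\end{proof}

\end{document}
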